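\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathbf E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\sP}{\mathsf P}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{Creep of a Langevin chain in a tilted random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an infinite elastic chain of massive particles. Each particle moves in its own random-walk potential, under friction, thermal noise and a constant tilt $\al$. This is the standard model of a domain wall in a random field, with inertia included. For every friction and every positive temperature we prove that the chain advances at positive speed however small the tilt, and that the speed is $\exp(-\al^{-1+o(1)})$ as $\al\to0$. This is the creep law, with the exponent predicted in the physics literature.
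\end{abstract}

\section{Introduction}

A domain wall pushed through a disordered crystal by a weak field is at rest most of the time and advances by sudden jumps. Carinci and Luckhaus \cite{CL} proposed to explain such motion by a rough and slightly tilted energy landscape, together with inertia and a heat bath. They studied a single Langevin particle in a tilted periodic potential, and proved that at the critical tilt a vanishing noise locks a running particle after a geometric number of wells. For later work on a single particle see \cite{CY,LRS}. An overdamped particle in a bounded random potential with finite range of dependence responds linearly to a small tilt \cite{GMP,BX}.

A wall is an extended object, and it is expected to behave differently. The smaller the tilt $\al$, the longer the piece of wall that must move in order to gain energy, and the higher the barrier. Scaling arguments of Ioffe and Vinokur \cite{IV} and of Nattermann \cite{Na} lead to the \emph{creep law}
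\begin{equation}\label{creep}
v(\al)\approx\exp(-c\,\al^{-\mu}),\qquad \al\to0 .
\end{equation}
For a line in the plane they give $\mu=1$ for random-field disorder and $\mu=1/4$ for random-bond disorder. The law is supported by renormalization group computations \cite{CGL} and by experiments on magnetic films \cite{Le}; see \cite{Fe} for a review.

The rigorous results on the dynamics that we know of concern zero temperature and no inertia. They show that an interface is pinned when the force is small \cite{DDS,DJS} and is not pinned when it is large \cite{CDL,BT}. Ground states in a random potential are studied in \cite{DEHP,OPW}. To our knowledge \eqref{creep} has not been derived for any model of an interface in a random medium.

Here we prove \eqref{creep} with $\mu=1$, up to logarithmic factors in the exponent, for a line in a random field. The friction is arbitrary. In particular it may be small, so that the chain overshoots barriers and the order-preserving property of overdamped interfaces \cite{Mi} fails.

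\subsection*{The problem}

Fix a friction $\gamma>0$, a noise intensity $\epsilon>0$ and a stiffness $\ka>0$. For a tilt $\al>0$ we consider the system
\begin{equation}\label{model}
\ddot x_i+\gamma\dot x_i+V_i'(x_i)=\ka\,\Delta x_i+\al+\epsilon\,\dot w_i,\qquad i\in\Z,
\end{equation}
where $\Delta x_i=x_{i+1}+x_{i-1}-2x_i$ and the $\dot w_i$ are independent white noises. The potentials are smoothed random walks:
\begin{equation}\label{pot}
V_i(0)=0,\qquad V_i'(y)=\sum_{k\in\Z}\xi_{ik}\,\varphi(y-k).
\end{equation}
The $\xi_{ik}$ are i.i.d., bounded, centered and not identically zero. The function $\varphi\ge0$ is smooth, vanishes outside $(-1,1)$ and satisfies $\sum_k\varphi(\cdot-k)=1$.

The initial positions and velocities are independent of each other, of the noise and of the disorder. The $x_i(0)$ have a common smooth density, supported in $[-1,1]$ and of finite Fisher information. The $\dot x_i(0)$ are centered Gaussians of variance $T=\epsilon^2/2\gamma$.

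The forces are globally Lipschitz, so \eqref{model} is well posed. Let $\bar x(t)$ be the expectation of $x_0(t)$ over all the randomness. By the ergodic theorem it is also the almost sure spatial average of the $x_i(t)$. We study
\[
v_-(\al):=\liminf_{t\to\infty}\frac{\bar x(t)}t,\qquad v_+(\al):=\limsup_{t\to\infty}\frac{\bar x(t)}t .
\]

\subsection*{Notation}

\begin{itemize}
\item $\PP,\EE$ refer to the disorder, and $\mathbf P,\E$ to the dynamics at fixed disorder.
\item The positive constants $c,C$, and those in $\cO(\cdot)$, depend only on the data of the model and on an upper bound for $\al$. The constants $C_*$ may also depend on $\al$ and on the length $\ell$ below. None depends on the time or on the number $N$ of particles.
\item $\cR$ denotes a nonnegative function of the disorder with $\EE\cR\le C_*N$. It may change from line to line.
\item $R_i(\delta):=\sup_y(|V_i(y)|-\delta|y|)$. By Hoeffding's inequality $\EE R_i(\delta)<\infty$ for $\delta>0$.
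\item $\cD(w):=\sum_i(w_{i+1}-w_i)^2$, and $\preceq$ is the stochastic order.
\end{itemize}

\subsection*{Basic parameters}

The change of time $t\mapsto\sqrt T\,t$ divides $\ka$, $V_i$ and $\al$ by $T$, and $\gamma$ by $\sqrt T$. So we may assume in the proofs that $T=1$.

Displacing a piece of chain of length $\ell$ by a height $h$ costs an elastic energy of order $h^2/\ell$ and changes the potential energy by about $\sqrt{\ell h}$. The two balance at $h=\ell$, so barriers at scale $\ell$ should be of order $\ell$. The tilt contributes $\al\ell^2$, and it takes over at $\ell\approx1/\al$. We work at scales which differ from $1/\al$ by logarithmic factors. For a large integer $\La$ we let $M$ be the least power of two with $M\ge\La^{13}$, and we set
\begin{equation}\label{scales}
\ell:=2^\La,\qquad L:=M\ell,\qquad U:=9\La^2L,\qquad \eta:=\ell^{-2}.
\end{equation}

\subsection*{The Result}

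\begin{thm}\label{TEO}
Let $\gamma,\epsilon,\ka>0$ be arbitrary. Then $v_-(\al)>0$ for every $\al>0$, and for $\al$ small enough
\begin{equation}\label{eq:TEO}
\exp\Big(-\frac{|\ln\al|^{6}}{\al}\Big)\le v_-(\al)\le v_+(\al)\le\exp\Big(-\frac1{\al\,|\ln\al|^{144}}\Big).
\end{equation}
\end{thm}

\begin{coro}
The creep exponent exists and equals one:
\[
\lim_{\al\to0}\frac{\ln\ln(1/v_\pm(\al))}{\ln(1/\al)}=1 .
\]
In particular the chain is never locked, but its response vanishes to every order in $\al$.
\end{coro}

The powers of the logarithm have not been optimized. We do not prove that $v_-=v_+$, and we do not treat random-bond disorder.

\section{Definitions}

\subsection*{Dynamics on a ring}

We replace $\Z$ by $\Z/N\Z$, where $N$ is a large power of two, and call $\bar x_N(t)$ the corresponding mean position. Gronwall's lemma in an exponentially weighted norm gives $\bar x_N(t)\to\bar x(t)$ for each $t$. Put $p=\dot x$ and
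\[
H(x):=\frac\ka2\cD(x)+\sum_i\big(V_i(x_i)-\al x_i\big),\qquad d\mu:=e^{-H(x)-|p|^2/2}\,dx\,dp .
\]
The operator norm of $\nabla^2H$ is bounded uniformly in $N$. The measure $\mu$ is invariant and has infinite mass. Let $h_t$ be the density of $(x(t),p(t))$ with respect to $\mu$, at fixed disorder. We use the Fisher informations
\[
I_i:=\int\frac{(\partial_{x_i}h_t)^2}{h_t}\,d\mu,\qquad I^p:=\int\frac{|\nabla_ph_t|^2}{h_t}\,d\mu,\qquad Q:=\int\frac{|\nabla_xh_t+\nabla_ph_t|^2}{h_t}\,d\mu,
\]
and $I:=\sum_iI_i$. We also use the overdamped generator $\cA:=\sum_i(\partial_i^2-\partial_iH\,\partial_i)$ and its semigroup $\sP_t$. Since $\partial_i\partial_jH\le0$ for $i\ne j$, $\sP_t$ maps increasing functions to increasing functions.

\subsection*{Segments}

For a segment $[i,j]$ of the chain let
\[
H_{ij}(x):=\sum_{i<r\le j}\Big(\frac\ka2(x_r-x_{r-1})^2+V_r(x_r)-\al x_r\Big),\qquad Z_{ij}(a,b):=\int e^{-H_{ij}(x)}\prod_{i<r<j}dx_r ,
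\]
where $x_i=a$ and $x_j=b$. The associated probability measure is $\mu^{ab}$. The \emph{chord} of $(a,b)$ is the affine function with these end values. An \emph{integer line} is an affine function from $\Z$ to $\Z$. The \emph{reference line} of $(a,b)$ is the integer line with value $\lfloor a\rfloor$ at $i$ and slope $\lfloor(b-a)/(j-i)\rfloor$.

For any integers $g_r$, the \emph{sheared} potentials $V_r(\cdot+g_r)-V_r(g_r)$ have the same joint law as the $V_r$. Let $Z^g$ be the partition function in the sheared potentials. If $\al=0$ and $g$ is an integer line of slope $\sigma$, then
\begin{equation}\label{shear}
Z_{ij}(g_i+a,g_j+b)=e^{-H_{ij}(g)-\ka\sigma(b-a)}\,Z^g_{ij}(a,b).
\end{equation}

A segment of length at most $\ell^2$ is \emph{regular along} an integer line $g$ if
\begin{equation}\label{reg}
\Big|\sum_{r\in A}\big(V_r(z_r)-V_r(z'_r)\big)\Big|\le\La\Big(1+\sum_{r\in A}|z_r-z_r'|\Big)^{1/2}
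\end{equation}
for every interval $A$ of interior sites and all affine $z,z'$ within distance $\ell^6$ of $g$ on $A$.

The segments $[k\ell,(k+1)\ell]$ are called \emph{cells}, and the segments $[kL,(k+1)L]$ \emph{blocks}. Consider a block and an integer line $g$ with $g_0\in\ell\Z$. Let $\hat\mu^{ab}$ be the measure $\mu^{ab}$ with $\al=0$, conditioned on $|x_r-g_r|\le2U$ for all $r$. The block is \emph{good along} $g$ if it is regular along $g$ and has the following property.

\medskip\noindent
(G) \emph{Let $(a_s,b_s)$ be any sequence of at most $\ell$ pairs, nondecreasing in both coordinates and within distance $U$ of the end values of $g$. Then there are a site $r\in\ell\Z$ in the middle half of the block and a level $y\in\ell\Z$ with $|y-g_r|\le L$ such that}
\[
\hat\mu^{a_sb_s}\{y-\eta\le x_r\le y\}\le e^{-\ell}\qquad\text{for every }s .
\]
Thus an ordered family of equilibrium paths cannot sweep a good block without leaving a gap.

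\subsection*{Windows and histories}

We call the site $k\ell$ of the ring the \emph{node} $k$. Let $\chi$ be equal to $1$ on $[0,\ell-\eta]$, decrease linearly to $0$ on $[\ell-\eta,\ell]$, and vanish elsewhere. For $J\in\Z^{N/\ell}$ define the number $G(J)$ and the probability measure $\nu_J$ by
\[
\nu_J(dx):=e^{G(J)-H(x)}\prod_k\chi(x_{k\ell}-\ell J_k)\,dx .
\]
Under $\nu_J$ each node is confined to a window of height $\ell$ and the other sites are free. By the Appendix, $G$ is submodular and $\nu_J\preceq\nu_{J'}$ when $J\le J'$. The \emph{stress} at the node $k$ is $\sigma_k:=J_{k+1}+J_{k-1}-2J_k$.

A \emph{step} of the node $k$ is a move $J\to J+e_k$. Its \emph{ramp} is the event $\{y-\eta\le x_{k\ell}\le y\}$, where $y=\ell(J_k+1)$. To a step we attach
\begin{equation}\label{diss}
X:=G(J+e_k)-G(J),\qquad \pi:=\nu_J(\text{ramp}),\qquad D:=|X|+\ln(1/\pi),
\end{equation}
and we call $D$ its \emph{dissipation}. A \emph{history} of length $m$ is a sequence of steps $0=J^0\to J^1\to\dots\to J^m$. We write $X_s,\pi_s,D_s$ for the step $J^s\to J^{s+1}$.

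\subsection*{Remarks}

The lower bound holds because a chain which produced too little entropy would be in local equilibrium, and the tilt would then bend it in the same direction everywhere. For the upper bound we compare the dynamics with the overdamped one, and the latter with a sum over histories. Property (G) forces every history to dissipate.

Several ingredients come from elsewhere. The mixed information $Q$ is a device of Villani \cite{Vi}. The shear symmetry goes back to \cite{SVBO}; it is used for ground states, along with multiscale decompositions, in \cite{DEHP,OPW}. The comparison with the measures $\nu_J$ is inspired by the duality of Diaconis and Fill \cite{DF}. Lemma \ref{greedy} is Edmonds' greedy inequality \cite{Ed}.

\section{Proof of the main result}

We deduce Theorem \ref{TEO} from three estimates. The first two are proved in Section \ref{sec:F} and the third in Section \ref{sec:D}.

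\begin{prop}\label{P1}
There is a constant $C_0$ such that, as $t\to\infty$ and uniformly in $N$,
\[
\EE\int_0^t(I+Q)\,ds\le C_0N\big(\al\,\bar x_N(t)+o(t)\big).
\]
\end{prop}

\begin{prop}\label{P2}
For every $\al>0$ there is $\iota(\al)>0$ such that, for all $t>0$,
\[
\liminf_{N\to\infty}\frac1{Nt}\,\EE\int_0^tI\,ds\ge\iota(\al).
\]
For small $\al$ one can take $\iota(\al)=\exp(-C\al^{-1}|\ln\al|^5)$.
\end{prop}

\begin{prop}\label{P3}
Let $\ell$ be large and $\al\ell M^6\le1$. There is $\cR$ such that every history, of any length $m$, satisfies
\[
\sum_{s<m}D_s\ge c\,\ell M^{-5}m-\cR .
\]
\end{prop}

In the next three Lemmas $\lambda:=2C_0\al$ and $f(x):=\exp(\lambda\sum_ix_i)$.

\begin{lemma}\label{transfer}
We have
\[
\lambda\sum_i\E x_i(t)\le\E\ln\sP_tf(x(0))+\frac14\int_0^tQ\,ds .
\]
\end{lemma}

\pf The function $u_s=\ln\sP_{t-s}f$ has bounded first and second derivatives in $x$, and $\partial_su=-\cA u-|\nabla u|^2$. Integrating by parts in $x$ and in $p$,
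\begin{align*}
\frac d{ds}\E u_s(x(s))&=\int\big(-\cA u-|\nabla u|^2+p\cdot\nabla u\big)h_s\,d\mu\\
&=\int\big(\nabla u\cdot(\nabla_xh_s+\nabla_ph_s)-|\nabla u|^2h_s\big)\,d\mu\le\frac Q4 .
\end{align*}
We integrate over $[0,t]$. \qed

\begin{lemma}\label{crude}
If $J\ge0$ and $\sum_kJ_k=m$, then
\begin{equation}\label{crude1}
G(J)-G(0)\ge\frac{\ka\ell}4\cD(J)-2\al\ell^2m-\cR,\qquad \nu_J(f)\le e^{\lambda\ell^2m+C_*N},
\end{equation}
with $\cR$ independent of $J$. Moreover $\nu_0\{x_i\ge1\text{ for all }i\}\ge e^{-C_*N}$.
\end{lemma}

\pf Let $z$ be the piecewise affine function with $z_{k\ell}=\ell J_k$. Then $z\ge0$ and $\sum z_i=\ell^2m$, so
\[
H(z)\ge\frac{\ka\ell}2\cD(J)-2\al\ell^2m-\sum_iR_i(\al).
\]
For $x=z+w$ we have
\[
H(x)\ge H(z)-\ka\sum_k\sigma_kw_{k\ell}+\frac\ka2\cD(w)-C\sum_i|w_i| .
\]
In the windows $0\le w_{k\ell}\le\ell$, hence $\ka|\sum\sigma_kw_{k\ell}|\le\frac{\ka\ell}4\cD(J)+CN$. The integral over $w$ contributes at most $e^{C_*N}$. Integrating only over $[1,2]^N$ shows that $G(0)\le CN$. This gives the first inequality, and with $z=0$ it gives the last one.

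Given the nodes, the cells are independent. In each of them the deviation $w'$ from the chord is a Gaussian bridge reweighted by $\exp(\cO(\sum|w'_i|))$. This gives the bound on $\nu_J(f)$. \qed

\begin{lemma}\label{onestep}
Let $F=\sP_tf$. Then $\nu_J(\cA F)\le\sum_kq_k(J)\,\nu_{J+e_k}(F)$, where, with the notation \eqref{diss},
\[
q_k(J):=3\ell^4e^{-X/2-D/8}.
\]
\end{lemma}

\pf Fix $k$ and let $y_0=\ell(J_k+1)$. Remove the $k$-th factor $\chi$ from $\nu_J$, without renormalizing. For the resulting measure let $\rho(y)$ be the density of $x_{k\ell}$, and $\langle\cdot\rangle_y$ the conditional mean given $x_{k\ell}=y$.

We integrate by parts in $\nu_J(\cA F)$. Only the nodes contribute. Since $F$ is increasing, the jump of $\chi$ at the bottom of a window gives a nonpositive term. So the node $k$ contributes at most
\[
\eta^{-1}\int_{y_0-\eta}^{y_0}\rho(y)\,\langle\partial_{k\ell}F\rangle_y\,dy .
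\]
The conditional law increases with $y$. Therefore $0\le\langle\partial_{k\ell}F\rangle_y\le\frac d{dy}\langle F\rangle_y$ and $\langle F\rangle_{y_0}\le\nu_{J+e_k}(F)$. As $F\ge0$, the contribution is at most $q\,\nu_{J+e_k}(F)$, with $q=\eta^{-1}\sup_{[y_0-\eta,y_0]}\rho$.

In a cell, $\mu^{ab}(\partial_rH)=0$ at the interior sites, so $|\mu^{ab}(\Delta x_r)|\le C$. Hence every bond has mean slope $(b-a)/\ell+\cO(\ell)$. It follows that $(\ln\rho)'=\ka\sigma_k+\cO(\ell)$ on $[y_0-\ell,y_0+\ell]$, and then that $X=-\ka\ell\sigma_k+\cO(\ell^2)$. So $\ln\rho$ oscillates by at most $(1+|X|)/8$ on $[y_0-\eta,y_0+\eta]$. Now $\pi$ is $\eta/2$ times an average of $\rho$ over $[y_0-\eta,y_0]$, and $e^{-X}\ge\int_{y_0}^{y_0+\eta}\rho$. We obtain
\[
q\le3\ell^4e^{|X|/8}\pi,\qquad\pi\le e^{-X+|X|/8}.
\]
If $X\le0$ the first inequality gives $q\le q_k(J)$. If $X>0$ we insert in it the bound $\pi\le\pi^{1/8}e^{-49X/64}$, which follows from the second. \qed

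\bigskip\noindent
{\bf Conclusion of the proof of Theorem \ref{TEO}.} We let $N\to\infty$ and then $t\to\infty$ in Propositions \ref{P1} and \ref{P2}. This gives $C_0\al\,v_-(\al)\ge\iota(\al)$, which proves both lower bounds.

For the upper bound let $\ell$ be the largest power of two with $\al\ell M^6\le1$. By Lemma \ref{onestep},
\[
\nu_J(\sP_tf)\le\nu_J(f)+\sum_kq_k(J)\int_0^t\nu_{J+e_k}(\sP_sf)\,ds .
\]
We iterate this inequality starting from $J=0$. The term of order $m$ is
\[
\frac{t^m}{m!}\sum_{\text{histories}}(3\ell^4)^m\exp\Big(-\frac{G(J^m)-G(0)}2-\frac18\sum_{s<m}D_s\Big)\,\nu_{J^m}(f).
\]
There are at most $N^m$ histories, and $(\lambda+\al)\ell^2\le C\ell M^{-6}$. By Lemma \ref{crude} and Proposition \ref{P3} this term is at most
\[
e^{\cR}\,\frac{(Nt\,e^{-c\ell/M^5})^m}{m!}.
\]
Since $\cA f\le CNf$, we have $\sP_sf\le e^{CNs}f$, so the remainder of the iteration tends to zero. Hence
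\[
\ln\nu_0(\sP_tf)\le Nt\,e^{-c\ell/M^5}+\cR .
\]
The function $\sP_tf$ is increasing and $x_i(0)\le1$. By Lemma \ref{crude}, $\sP_tf(x(0))\le e^{C_*N}\nu_0(\sP_tf)$. Lemma \ref{transfer} and Proposition \ref{P1} now give
\[
2C_0\al\,\bar x_N(t)\le t\,e^{-c\ell/M^5}+C_*+C_0\big(\al\,\bar x_N(t)+o(t)\big).
\]
Thus $C_0\al\,v_+(\al)\le e^{-c\ell/M^5}$. Finally $\ell/M^5\ge c\,\al^{-1}M^{-11}\ge c\,\al^{-1}|\ln\al|^{-143}$. \qed

\section{Equilibrium paths}

In this Section we show that segments are regular, and blocks are good, with high probability. From now on $\ell$ is large.

\begin{lemma}\label{regular}
A given segment of length at most $\ell^2$ is regular along a given integer line with probability at least $1-e^{-c\La^2}$.
\end{lemma}

\pf The sum in \eqref{reg} is a linear combination of the $\xi_{rk}$. Its coefficients are bounded by $1$, and their absolute values add up to $\sum|z_r-z'_r|$. By Hoeffding's inequality, \eqref{reg} with $\La/4$ in place of $\La$ fails with probability at most $2e^{-c\La^2}$. We take a union bound over the $\ell^C$ choices of $A,z,z'$ with end values in $\ell^{-2}\Z$. Rounding $z,z'$ to such values changes both sums by $\cO(1)$. \qed

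\medskip
Bisect a segment repeatedly, each time at the integer part of the midpoint. For an interval $A$ of this family with length $|A|\ge2$, let $\tau_A$ be the tent of height one over $A$ with its peak at the bisection point. Let $x_A$ be the value of $x$ at that point minus the value of the chord of $x$ over $A$. If $z$ is the chord of the whole segment, then $x-z=\sum_Ax_A\tau_A$. The tents are orthogonal for $\cD$, so $\cD(x-z)\ge\sum_A4x_A^2/|A|$.

Suppose that we add the tents to $z$ one at a time, from the longest to the shortest. Within the range of \eqref{reg}, the tent over $A$ changes $\sum_rV_r$ by at most
\begin{equation}\label{tent}
2\La\,\big(1+|A|\,|x_A|\big)^{1/2}.
\end{equation}

\begin{lemma}\label{local}
Let $[i,j]$ have length $n\ge\ell$ and lie in a segment which is regular along $g$. Let $0\le\al\le1/n$, let $a,b$ be within $\ell^3$ of $g_i,g_j$, and let $z$ be their chord. Then
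\begin{equation}\label{loc}
\ln Z_{ij}(a,b)=-H_{ij}(z)+\cO(\La^3n),\qquad\mu^{ab}\big\{\max_r|x_r-z_r|>\La^2n\big\}\le e^{-n}.
\end{equation}
The first estimate remains true if the integral is restricted to $|x_r-g_r|\le2U$, provided that $z$ satisfies this constraint.
\end{lemma}

\pf Let $w=x-z$, so that $\max|w|^2\le n\cD(w)$. We claim that
\[
\Big|\sum_r\big(V_r(x_r)-V_r(z_r)\big)\Big|\le\frac\ka8\cD(w)+C\La^3n .
\]
If $\max|w|\le\ell^5$, we bound \eqref{tent} by $\ka x_A^2/2|A|+C\La^{4/3}|A|$ and sum over the $\cO(\La)$ generations. Otherwise the left side is at most $Cn\max|w|\le C\cD(w)/\ell$.

Also $|\al\sum w_r|\le\frac\ka8\cD(w)+Cn$. Therefore $H_{ij}(x)\ge H_{ij}(z)+\frac\ka4\cD(w)-C\La^3n$. On the other hand $H_{ij}(x)\le H_{ij}(z)+Cn$ on each unit cube with a vertex at $z$. All the assertions follow, because $\int e^{-\ka\cD(w)/8}dw\le e^{Cn}$ and $\cD(w)\ge\La^4n$ on the event in \eqref{loc}. \qed

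\medskip
In the rest of the Section $\al=0$. The error in \eqref{loc} is larger than the barriers we are looking for, so we need a finer estimate.

\begin{lemma}\label{variance}
Let $Z,Z'$ be two partition functions of the same segment, which differ by their end values and by linear terms in the energy. Omit the potentials at the ends. Suppose that the Gibbs measures are ordered, $\langle\cdot\rangle\preceq\langle\cdot\rangle'$, for every disorder. Then
\[
\mathrm{Var}\,\ln\frac{Z'}Z\le C\,\EE\sum_r\big(\langle x_r\rangle'-\langle x_r\rangle\big).
\]
\end{lemma}

\pf Let $\phi=\int_{-\infty}^{x_r-k}\varphi$ and $d_{rk}=\langle\phi\rangle'-\langle\phi\rangle\in[0,1]$. Adding a bounded number $s$ to $\xi_{rk}$ changes $\ln(Z'/Z)$ by $\ln\langle e^{-s\phi}\rangle'-\ln\langle e^{-s\phi}\rangle$. A monotone coupling bounds this in absolute value by $Cd_{rk}$. Moreover $\sum_kd_{rk}^2\le\sum_kd_{rk}=\langle x_r\rangle'-\langle x_r\rangle$. We conclude by the Efron--Stein inequality. \qed

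\medskip
Let $Z^*$ be $Z_{0\ell}$ restricted to $|x_r|\le2\La^2\ell$. We say that the cell $[0,\ell]$ contains an \emph{obstacle} if
\begin{equation}\label{obst}
Z^*(0,0)\le e^{-(\ka+5)\ell}\,Z^*(\pm\ell,0)\qquad\text{for both signs.}
\end{equation}

\begin{lemma}\label{obstacle}
There is $\delta>0$ such that \eqref{obst} has probability at least $\delta$ for all large $\ell$.
\end{lemma}

\pf By Lemmas \ref{regular} and \ref{local}, $Z/2\le Z^*\le Z$ for the three pairs of end values, with probability tending to one. So it suffices to prove the statement for $Z=Z_{0\ell}$, with $\ka+6$ in place of $\ka+5$. Below, $\theta$ is a large integer and the constants do not depend on it. Let $n=\lfloor\ell/\theta^2\rfloor$.

\emph{Step 1.} By \eqref{shear}, $\ln(Z(\pm\ell,0)/Z(0,0))$ has mean $-\ka\ell/2$, and the means of $x_r$ under the two measures differ in expectation by $\ell-r$. By Lemma \ref{variance} the variance is $\cO(\ell^2)$. Hence, with probability at least $0.9$,
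\begin{equation}\label{ob1}
Z(0,0)\le e^{C\ell}Z(\pm\ell,0).
\end{equation}

\emph{Step 2.} For $1\le i\le n$ let $Y_i=\ln\mu^{00}(e^{\ka\theta x_i})$. Let $\psi$ solve $-\Delta\psi=\theta\mathbf 1_{\{i\}}$ with zero end values, so that $\psi_i\le\theta i$. Translation by $\psi$ removes the linear term and produces a factor $e^{\ka\theta\psi_i/2}$. Replacing $V_r(\cdot+\psi_r)$ by $V_r(\cdot+\lfloor\psi_r\rfloor)$ changes the energy by $\cO(\ell)$. By shear symmetry, $\EE Y_i\le\ka\theta^2i/2+C\ell\le C\ell$.

The measure with the linear term increases if we raise its right end to $\theta i$. It then becomes a copy of $\mu^{00}$ sheared by the integers $\theta\min(r,i)$. Lemma \ref{variance} thus gives $\mathrm{Var}\,Y_i\le C\theta i\ell\le C\ell^2$. The same bounds hold with $-\theta$ in place of $\theta$. By Markov's inequality, outside an event of probability $C/\theta$,
\[
\mu^{00}\{|x_i|>\ell/4\}\le2e^{-\ka\theta\ell/8}.
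\]
By shear symmetry the same is true for the distance to the chord under $\mu^{\pm\ell,0}$.

Call a path \emph{typical} if it is within $\ell/4$ of its chord at no fewer than $0.9n$ of the sites $1,\dots,n$. For large $\theta$, with probability at least $0.9$, each of the three measures satisfies the last bound at $0.9n$ of these sites. It then gives mass at least $1-2\ell e^{-\ka\theta\ell/8}$ to typical paths.

\emph{Step 3.} We modify the disorder at the sites $1\le i\le n$. Let $\xi'$ be an independent copy of $\xi$. For each $k$ with $\ell/3\le|k|\le2\ell/3$, independently and with probability $\rho/\ell$, replace $\xi_{ik}$ by $\xi_{ik}\vee\xi'_{ik}$ if $k<0$, and by $\xi_{ik}\wedge\xi'_{ik}$ if $k>0$. Let $S_i^-$ be the total increase and $S_i^+$ the total decrease at the site $i$. They have the same mean $B$ and variance at most $CB$. We choose $\rho$ so that $nB=\ka\theta\ell/20$. Then $B$ and $\rho$ are of order $\theta^3$.

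Put $e_i=|S_i^+-B|+|S_i^--B|$. For large $\theta$ we have $\sum e_i\le0.05\,nB$ with probability at least $0.9$. Up to an irrelevant constant, the function added to $V_i$ takes values in $[-e_i,B+e_i]$. It is at least $B-e_i$ for $|y|\le\ell/4$ and at most $e_i$ for $|y|\ge0.7\ell$. So the added energy is always at least $-0.05\,nB$. It is at least $0.85\,nB$ on typical paths starting from $0$, and at most $0.15\,nB$ on typical paths starting from $\pm\ell$. The modified partition functions therefore satisfy
\[
\tilde Z(0,0)\le2e^{-0.85\,nB}Z(0,0),\qquad\tilde Z(\pm\ell,0)\ge\tfrac12e^{-0.15\,nB}Z(\pm\ell,0).
\]
In view of \eqref{ob1}, for a large fixed $\theta$ the modified disorder has the required property with probability at least $0.7$.

Each modified variable has a density within $\rho/\ell$ of $1$ with respect to the original law, and there are fewer than $\ell^2$ of them. So the joint density has second moment at most $e^{\rho^2}$. By the Cauchy--Schwarz inequality the original probability is at least $0.49\,e^{-\rho^2}$. \qed

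\medskip
An obstacle only stops paths with a suitable slope. The next proof shows that the slopes of an ordered family are predictable from the disorder on the left, up to a small amount of information. The family cannot then avoid all the obstacles.

\begin{prop}\label{good}
A given block is good along a given integer line $g$ with $g_0\in\ell\Z$ with probability at least $1-e^{-c\La^2}$.
\end{prop}

\pf By shear symmetry we take the block $[0,L]$ and $g=0$. Let $\hat Z_{ij}$ be the partition functions restricted to $|x_r|\le2U$. They are totally positive kernels on $[-2U,2U]$, and they compose by integration. If the block is regular, \eqref{loc} and \eqref{reg} give
\begin{equation}\label{osc}
|\ln\hat Z_{0r}(a,y)|\le C\La^4L\qquad\text{for }L/4\le r\le L,\ |a|\le U,\ |y|\le2U .
\end{equation}

\emph{Step 1: one function for the whole family.} Let $(a_s,b_s)$ be as in (G). Define $c_s>0$ recursively by $c_{s+1}\hat Z_{0L}(a_{s+1},b_{s+1})=c_s\hat Z_{0L}(a_s,b_{s+1})$. By total positivity, $q\mapsto c_q\hat Z_{0L}(a_q,b_s)$ is maximal at $q=s$. Put $\Psi_r(y)=\sum_sc_s\hat Z_{0r}(a_s,y)$. There are at most $\ell$ pairs, so
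\begin{equation}\label{dom}
\hat\mu^{a_sb_s}\{x_r\in dy\}\le\ell\;\frac{\Psi_r(y)\,\hat Z_{rL}(y,b_s)}{\Psi_L(b_s)}\,dy ,
\end{equation}
and the fraction is a probability density in $y$.

\emph{Step 2: there are few such functions.} Write $\hat Z=\hat Z_{0,L/4}$ and $u(y)=\ln(\hat Z(U,y)/\hat Z(-U,y))$. By total positivity the increments of $\ln(\Psi_{L/4}/\hat Z(-U,\cdot))$ lie between $0$ and those of $u$. So this function is a $1$-Lipschitz function of $u(y)-u(-2U)$, which belongs to $[0,C\La^4L]$ when the block is regular.

Up to additive constants, the $1$-Lipschitz functions on that interval can be approximated within $\ell$ by a fixed family of $\exp(C\La^4M)$ functions $\omega$. We extend these to the half-line by constants. For each $\omega$ put
\[
\Psi^\omega_{L/4}(y)=\hat Z(-U,y)\,e^{\omega(u(y)-u(-2U))},
\]
and define $\Psi_r^\omega$ for $r>L/4$ by integrating against $\hat Z_{L/4,r}$. Then $\Psi^\omega_r$ depends only on the potentials at the sites up to $r$. If the block is regular, each family $(a_s,b_s)$ admits an $\omega$ and a normalization of the $c_s$ such that
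\begin{equation}\label{net}
|\ln\Psi_r-\ln\Psi_r^\omega|\le\ell\qquad\text{for all }r\ge L/4 .
\end{equation}

\emph{Step 3: there are many trials.} Fix $\omega$ and let $R=\lceil C_1\La^2\sqrt M\rceil$, with $C_1$ large. We make one trial for each $r\in\ell\Z\cap[L/4,3L/4)$ and each $j_0\in10R\Z\cap[-M/2,M/2]$. Let $\sigma$ be the smallest integer in $[-R,R]$ which minimizes
\[
\ln\Psi^\omega_r\big((j_0+\sigma)\ell\big)+\ka\ell\sigma^2/2,
\]
and put $y=(j_0+\sigma)\ell$. The trial succeeds if the cell $[r,r+\ell]$, sheared by the line $y+\sigma(\cdot-r)$, contains an obstacle.

Condition on the potentials at the sites up to $r$. The trials at $r$ then depend on disjoint sets of variables $\xi_{ik}$ with $r<i<r+\ell$. So they are conditionally independent, and each succeeds with probability at least $\delta$. There are at least $cM^{3/2}\La^{-2}$ trials in all. Since $M\ge\La^{13}$, the probability that for some $\omega$ all the trials fail is at most
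\[
\exp\big(C\La^4M-c\,\delta M^{3/2}\La^{-2}\big)\le e^{-M}.
\]

\emph{Step 4: a success produces a gap.} Suppose that the block is regular and that every $\omega$ has a successful trial. Given the family, take $\omega$ as in \eqref{net} and one of its successful trials. We have $|y|\le L$. By \eqref{osc} and \eqref{net}, $\ln\Psi_r^\omega$ oscillates by at most $C\La^4L$. Hence $|\sigma|<R$ if $C_1$ is large, and minimality gives
\[
\Psi_r^\omega(y\pm\ell)\ge e^{\mp\ka\ell\sigma-\ka\ell/2}\,\Psi_r^\omega(y).
\]
Let $z_*=y+\sigma\ell$. By \eqref{shear}, \eqref{obst} and \eqref{loc},
\[
\hat Z_{r,r+\ell}(y\pm\ell,z_*)\ge\tfrac12\,e^{\pm\ka\ell\sigma+(\ka+5)\ell}\,\hat Z_{r,r+\ell}(y,z_*).
\]
We multiply the two inequalities and use \eqref{net}. The logarithms of all the kernels are $CU$-Lipschitz, and $\eta U\to0$. So for $y'\in[y-\eta,y]$ and $z=z_*$,
\[
\Psi_r(y')\,\hat Z_{r,r+\ell}(y',z)\le e^{-2\ell}\,\Psi_r(y'\pm\ell)\,\hat Z_{r,r+\ell}(y'\pm\ell,z).
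\]
By total positivity this holds with the sign $+$ for all $z\ge z_*$, and with the sign $-$ for all $z\le z_*$. We bound the left side by the sum of the two right sides, and integrate against $\hat Z_{r+\ell,L}(z,b_s)$. It follows that the density in \eqref{dom} gives mass at most $e^{-2\ell}$ to $[y-\eta,y]$. This proves (G). \qed

\section{Estimates of the Fisher information}\label{sec:F}

\noindent{\bf Proof of Proposition \ref{P1}.} The forces $\al-V_i'$ are bounded, so It\^o's formula gives
\[
\frac d{dt}\,\E\Big(\frac{|p|^2}2+\frac\ka2\cD(x)\Big)\le-\frac\gamma2\E|p|^2+CN .
\]
Therefore $\sum_i\E|x_i(t)|\le CN(1+t)$.

Let $\mathcal S(t)=\int h_t\ln h_t\,d\mu$. The usual entropy balance reads $\gamma\int_0^tI^p\le\mathcal S(0)-\mathcal S(t)$, and $\mathcal S(0)\le CN$. Fix $\delta>0$. The relative entropy of the law at time $t$, with respect to the probability density proportional to $\exp(-|p|^2/2-\delta\sum|x_i|)$, is nonnegative. This gives
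\[
-\mathcal S(t)\le\sum_i\Big(\al\E x_i(t)+2\delta\E|x_i(t)|+R_i(\delta)+\ln\frac C\delta\Big).
\]
Since $\delta$ is arbitrary,
\begin{equation}\label{ent}
\gamma\,\EE\int_0^tI^p\,ds\le N\big(\al\,\bar x_N(t)+o(t)\big).
\end{equation}

Next, $h_{t+s}(\zeta)=E\,h_t(\zeta_s)$, where $\zeta_s=(x,p)$ starts from $\zeta$ and solves
\[
dx=-p\,ds,\qquad dp=(\nabla H-\gamma p)\,ds+\sqrt{2\gamma}\,dw .
\]
This diffusion also preserves $\mu$. The derivatives of its drift are bounded, so $h_t$ is smooth with bounded derivatives, like $h_0$. Differentiating the flow, for $s\le1$,
\begin{align*}
\nabla_xh_{t+s}(\zeta)&=E\big[\big((1+\cO(s^2))\nabla_xh_t+\cO(s)\nabla_ph_t\big)(\zeta_s)\big],\\
\nabla_ph_{t+s}(\zeta)&=E\big[\big((-s+\cO(s^2))\nabla_xh_t+(1+\cO(s))\nabla_ph_t\big)(\zeta_s)\big].
\end{align*}
The error terms are random matrices, with deterministic bounds in operator norm which do not depend on $N$.

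We apply the inequality $|EY|^2/Eh\le E(|Y|^2/h)$ and integrate over $\mu$. This shows first that $I+I^p\le CNe^{Ct}$. Applied to the sum of the two lines, it gives
\[
\sqrt{Q(t+s)}\le(1-s)\sqrt{Q(t)}+Cs\sqrt{I^p(t)}+Cs^2\sqrt{I(t)} .
\]
Hence $Q(t+s)-Q(t)\le s\,(CI^p(t)-Q(t))+Cs^2Ne^{Ct}$. We integrate in $t$, divide by $s$ and let $s\to0$. We get $\int_0^tQ\le CN+C\int_0^tI^p$. Since $I\le2Q+2I^p$, the result follows from \eqref{ent}. \qed

\bigskip\noindent
{\bf Proof of Proposition \ref{P2}.} In this proof $\ell$ is the smallest power of two which exceeds a large constant and satisfies
\[
K:=\frac{\al\ell}{16\ka}\ge\La^2 .
\]
Put $\iota=\exp(-C_2\La^2\sqrt K\,\ell)$, with $C_2$ large. For small $\al$ we have $K\le2\La^2$, so $\iota\ge\exp(-C\al^{-1}|\ln\al|^5)$.

Fix $t$ and suppose that $\EE\int_0^tI<Nt\iota$ for arbitrarily large $N$. Let $\bar P$ be the joint law of the disorder and of $x$ at a uniform time in $[0,t]$. It is invariant under rotations of the ring. An integration by parts gives
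\[
\E(\partial_iH)^2\le C+\big(I_i\,\E(\partial_iH)^2\big)^{1/2},
\]
so that
\begin{equation}\label{curv}
\bar E(\Delta x_i)^2\le C .
\end{equation}

\emph{Step 1: the chain cannot select rare environments.} Call a cell irregular if it is not regular along the reference line of its end values. We show that $[0,\ell]$ is irregular with $\bar P$-probability at most $C\ell^{-3}$ for large $N$.

Outside an event of probability $C\ell^{-3}+o(1)$ we have $|x_0|+|x_1|\le N$ and $\sum|\Delta x_i|\le\ell^3N$. Suppose that such a configuration has $n=N/\ell^4$ irregular cells. We count the possible lists of their positions and reference lines. There are at most $N^C$ choices for the first entry. For $j\ge2$ let $d_j$ be the distance between the left ends of the $(j-1)$-th and the $j$-th cell. Let $c_j$ be the least positive integer bounding $\sum|\Delta x_i|$ over these two cells and the sites between them.

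We have $\sum(d_j+c_j)\le4\ell^7n$, so there are at most $\ell^{Cn}$ sequences $(d_j,c_j)$. Given $d_j$, $c_j$ and the previous line, there are at most $Cd_jc_j^2$ choices for the next line. By the inequality of arithmetic and geometric means, the number of lists is at most $N^C\ell^{Cn}$. Distinct cells are independent, so by Lemma \ref{regular} each list occurs with probability at most $e^{-c\La^2n}$. The total tends to zero as $N\to\infty$, and the claim follows by rotation invariance.

Let $\Omega$ be the event that $[0,\ell]$ is not irregular and that $x$ is within $\ell^5$ of its chord there. By the claim and \eqref{curv}, $\bar P(\Omega^c)\le C\ell^{-3}$.

\emph{Step 2: the chain is bent by the tilt.} For a dyadic interval $A\subset[0,\ell]$ with $|A|\ge2$ put $w_A=x_A-\al|A|^2/8\ka$. Adding a multiple of $\tau_A$ to $x$ changes only this coefficient. The elastic energy and the tilt together depend on it through the term $2\ka w_A^2/|A|$. Note that $\al|A|^2/8\ka\le2K|A|$, with equality for $A=[0,\ell]$.

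Let $\Omega_A^\pm$ be the part of $\Omega$ where $\pm w_A>K|A|$ and $|w_{A'}|\le K|A'|$ for all dyadic $A'\subsetneq A$. Put $\tau=\mp K|A|\tau_A$. For $x\in\Omega_A^\pm$, the term $2\ka w_A^2/|A|$ decreases along $x+s\tau$, $0\le s\le1$, by at least $2\ka K^2|A|$ in total. To estimate the change of $\sum V_r$ we remove the finer tents, move the tent over $A$, and put the finer tents back. By \eqref{reg} and \eqref{tent} the change is at most $C\La^2\sqrt K|A|$. Since $K\ge\La^2$,
\[
H(x+\tau)\le H(x)-\ka\La^4,\qquad H(x+s\tau)\le H(x)+C\La^2\sqrt K\,\ell .
\]
At any fixed time we have
\[
\sqrt{h(x,p)}\le\sqrt{h(x+\tau,p)}+\int_0^1\big|\tau\cdot\nabla_x\sqrt h\big|(x+s\tau,p)\,ds .
\]
We take norms in $L^2(\Omega_A^\pm,\mu)$ and translate the variable $x$. This gives
\[
\mathbf P(\Omega_A^\pm)\le2e^{-\ka\La^4}+e^{C\La^2\sqrt K\ell}\sum_{0<i<\ell}I_i .
\]
After averaging, the union of all the $\Omega_A^\pm$ has $\bar P$-probability at most $\ell^{-3}$ if $C_2$ is large.

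On the rest of $\Omega$ we have $|w_A|\le K|A|$ for every $A$. Hence
\[
Y:=x_{\ell/2}-\tfrac12(x_0+x_\ell)\ge K\ell
\]
outside an event of probability $C\ell^{-3}$. By \eqref{curv}, $\bar EY^2\le C\ell^4$. So $\bar EY\ge K\ell/2-C\ell^{1/2}>0$. But $\bar EY=0$ by rotation invariance, a contradiction. \qed

\section{Estimate of the dissipation}\label{sec:D}

We now prove Proposition \ref{P3}. We fix a history of length $m$ and put
\[
\Sigma:=\frac1\ell\Big(m+\sum_{s<m}D_s\Big).
\]
The variables $\cR$ below do not depend on the history.

\subsection*{Exceptional steps}

Along the history, the values of $J$ at the two ends of a cell or of a block perform an up-right path in $\Z^2$ starting from the origin. A point $(a,b)$ is \emph{bad} if the cell is not regular, or the block is not good, along the reference line of $(\ell a,\ell b)$.

\begin{lemma}\label{bad}
The total number of bad points on the paths of all the cells and blocks is at most $C\Sigma+\cR$.
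\end{lemma}

\pf Fix a cell or a block. By Lemma \ref{regular} and Proposition \ref{good}, a point is bad with probability at most $e^{-c\La^2}$. This event depends only on the $\xi_{rk}$ with $r$ an interior site and $k$ within $2\ell^6$ of the chord. If two points are ordered and at least $\ell^9$ steps apart, their chords are at distance at least $\ell^8$ at every interior site. So the events are independent along any increasing chain of points with this spacing.

The square $[0,n\ell^{10}]^2$ contains at most $\binom{n\ell^{10}+n}{n}^2\le\ell^{Cn}$ increasing chains of $n$ points. The probability that one of them has this spacing and consists of bad points is thus at most $2^{-n}$. Let $n_*\ge0$ be the largest $n$ for which this happens. Then $\EE n_*\le2$, and a path with $S$ steps contains at most $S/\ell+\ell^9(n_*+1)$ bad points. The lengths of all the paths add up to at most $4m$. \qed

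\medskip
A step of the node $k$ is \emph{strained} if, just before it, one of $|\sigma_{k-1}|$, $|\sigma_k|$, $|\sigma_{k+1}|$ exceeds $\La^4$.

\begin{lemma}\label{strain}
The sum $\sum_k|J^m_{k+1}-J^m_k|$ and the number of strained steps are at most $C\Sigma+\cR$.
\end{lemma}

\pf We have $G(J^m)-G(0)\le\sum D_s$ and $\al\ell\le1$. So \eqref{crude1} gives $\cD(J^m)\le C\ell\Sigma+\cR$. The first assertion follows from $|z|\le\ell+z^2/\ell$.

Let $\psi(\sigma)=\mathrm{sign}(\sigma)(|\sigma|-\La^4)_+$. A strained step changes some $\psi(\sigma_k)$ by at least one. The total variation of $\psi(\sigma_k)$ along the history is at most twice its downward variation plus the final value of $|\sigma_k|$. The final values are controlled by the first assertion. The function $\psi(\sigma_k)$ decreases only at a step of the node $k$ itself made with $|\sigma_k|\ge\La^4-1$, and then by at most $2$. It remains to count these steps.

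Those at which one of the two adjacent cells is at a bad point are counted by Lemma \ref{bad}. For the others, \eqref{loc} and \eqref{reg} applied to the two cells give $X=-\ka\ell\sigma_k+\cO(\La^3\ell)$. So each of them has $D\ge\ell$, and there are at most $\Sigma$ of them. \qed

\subsection*{Dissipation in a block}

\begin{lemma}\label{greedy}
Let $s_1\le s\le s_2$ and $J^{s_1}\le J'\le J^{s_2}$. Then $G(J')\ge G(J^s)-\sum|X_q|$. The sum is over the steps $q\in[s_1,s_2)$ of the nodes at which $J'$ and $J^s$ differ.
\end{lemma}

\pf Let $k$ be the node which moves at step $q$. If $J_k^{q}<J'_k$, submodularity gives $G(J'\wedge J^{q+1})-G(J'\wedge J^q)\ge X_q$. Otherwise this difference is zero. So $G(J')-G(J^{s_1})$ is at least the sum of the $X_q$ over the steps with $J_k^q<J_k'$. For $J'=J^s$ there is equality. We subtract the two relations. \qed

\medskip
Consider a block, and label its nodes $0,\dots,M$. Cut the history at the first times at which $J_0+J_M$ reaches the multiples of $M^4$. The complete pieces are the \emph{epochs} of the block. The \emph{centre} of an epoch is the first time at which $J_0+J_M$ has increased by $M^4/2$.

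\begin{lemma}\label{epoch}
In every epoch at least one of the following occurs.
\begin{itemize}
\item[(i)] One of the nodes $0,\dots,M$ makes a strained step.
\item[(ii)] The point $(J_0,J_M)$ at the centre is bad.
\item[(iii)] The steps of the nodes $1,\dots,M-1$ have total dissipation larger than $\ell/10$.
\end{itemize}
\end{lemma}

\pf Suppose that none of them occurs. We call $1,\dots,M-1$ the inner nodes.

\emph{Step 1: the stresses are moderate.} Let $k$ be an inner node. Once $|\sigma_k|>\La^4$, the nodes $k-1,k,k+1$ cannot move again during the epoch. So either $|\sigma_k|\le\La^4+2$ throughout, or these three nodes do not move at all. In both cases the total advance $w$ during the epoch satisfies $|\Delta w_k|\le2\La^4+4$. If the second case occurred at some node, we would get $w\le C\La^4M^2$ on the whole block, whereas $w_0+w_M=M^4$. Hence the first case holds at all inner nodes, and $J$ stays within $\La^4M^2$ of its chord. In particular the inner nodes make at most $2M^5\le\ell$ steps.

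\emph{Step 2: the windows follow equilibrium paths.} Let $g$ be the reference line at the centre. The block is good along $g$. The \emph{middle period} consists of the times $s$ at which $J_0+J_M$ is within $8\La^2M$ of its value at the centre. At such a time the end values $a=x_0$ and $b=x_L$ are within $U$ of those of $g$, $\nu_{J^s}$-almost surely.

Fix $s$ in the middle period. Let $\mathcal J$ be the set of the $J'$ which differ from $J^s$ only at inner nodes, and there by at most $M^3/4$. At every inner node the chord of $J$ advances by at least $M^3/3$ between the beginning of the epoch and $s$, and again between $s$ and the end. By Step 1, Lemma \ref{greedy} applies within the epoch. So $G(J')\ge G(J^s)-\ell/10$ for all $J'\in\mathcal J$.

Let $\chi_{J'}$ be the product of the window functions of the inner nodes. The sum $\sum_{\mathcal J}\chi_{J'}$ equals one if $x$ is within $\La^2L$ of the chord of $(a,b)$ and no inner node lies on a ramp. Given its neighbours, a site has a density bounded by $C$. So these ramps have total $\mu^{ab}$-probability at most $CM^4\eta$. With \eqref{loc} we get $\mu^{ab}(\sum_{\mathcal J}\chi_{J'})\ge1/2$. Therefore
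\begin{equation}\label{calib}
\nu_{J^s}\Big(\frac1{\mu^{ab}(\chi_{J^s})}\Big)\le2\sum_{J'\in\mathcal J}e^{G(J^s)-G(J')}\le2M^{3M}e^{\ell/10}\le e^{\ell/8}.
\end{equation}
In particular $\mu^{ab}(\chi_{J^s})\ge e^{-\ell/8}$ for some $a,b$ in the end windows. By \eqref{loc}, $\ell J^s$ is within $\La^2L+2\ell$ of its own chord.

At the centre this chord is within $L$ of $g$. On the middle half of the block it advances by at least $2\La^2L$ in each half of the middle period. So there $\ell J$ passes from below $g-2L$ to above $g+2L$. Consequently, for every $r$ and $y$ allowed in (G), the event $\{y-\eta\le x_r\le y\}$ is the ramp of a step of the middle period.

\emph{Step 3: no gap is left.} Consider the steps $s$ of inner nodes in the middle period. Let $E_s$ be the ramp of the step and $\nu'_s=\nu_{J^s}(\,\cdot\,|E_s)$. Given $(a,b)$, the $\nu_{J^s}$-probability of $E_s$ is at most $\mu^{ab}(E_s)/\mu^{ab}(\chi_{J^s})$. Also $\pi_s\ge e^{-\ell/10}$. So \eqref{calib} gives
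\[
\nu'_s\Big(\frac1{\mu^{ab}(E_s)}\Big)\le\frac{e^{\ell/8}}{\pi_s}\le e^{\ell/4}.
\]
Since $\nu_{J^s}\preceq\nu_s'\preceq\nu_{J^{s+1}}$, the measures $\nu'_s$ increase with $s$. We couple them monotonically and sum the last inequality over the at most $\ell$ steps. Some realization of the coupling provides nondecreasing pairs $(a_s,b_s)$ with
\[
\mu^{a_sb_s}(E_s)\ge\ell^{-1}e^{-\ell/4}\qquad\text{for all }s .
\]
By (G) and Step 2, $\hat\mu^{a_sb_s}(E_s)\le e^{-\ell}$ for one of these steps. In the strip $|x-g|\le2U$ the tilt term of the energy oscillates by at most $4\al LU\le\ell/2$. Together with \eqref{loc} this gives $\mu^{a_sb_s}(E_s)\le e^{-\ell/2}+e^{-L}$, a contradiction. \qed

\bigskip\noindent
{\bf Proof of Proposition \ref{P3}.} A node belongs to at most two blocks. By Lemmas \ref{bad}, \ref{strain} and \ref{epoch}, the total number of epochs of all the blocks is at most $C\Sigma+\cR$. The final value of $J$ at the left end of a block is at most $M^4$ times one plus its number of epochs. Using the first assertion of Lemma \ref{strain} for the other nodes, we obtain
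\[
m=\sum_kJ_k^m\le CM^5\Sigma+\cR=\frac{CM^5}\ell\Big(m+\sum_{s<m}D_s\Big)+\cR .
\]
For large $\ell$ we have $CM^5/\ell\le1/2$, and the Proposition follows. \qed

\section{Appendix}

We collect the classical facts used above.

\paragraph{Total positivity.} A function $F\ge0$ on a product of subsets of $\mathbb R$ is totally positive (of order two) if $F(x\vee y)F(x\wedge y)\ge F(x)F(y)$. This property is preserved by products and by integrating out variables. If two probability densities satisfy $F_2(x\vee y)F_1(x\wedge y)\ge F_2(x)F_1(y)$, then $F_1\preceq F_2$. See \cite{KR} for both statements. A finite stochastically increasing sequence of laws on $\mathbb R^N$ can be realized by an increasing sequence of random vectors \cite{KKO}.

The functions $e^{-\ka(x-y)^2/2}$ and $(y,j)\mapsto\chi(y-\ell j)$ are totally positive, and so is any nonnegative function of one variable. Hence the kernels $Z_{ij}$ and $\hat Z_{ij}$ are totally positive, and $G$ is submodular:
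\[
G(J\vee J')+G(J\wedge J')\le G(J)+G(J').
\]
For the same reason our Gibbs measures increase when an end value or a window is raised, when an upward force is added, and when a coordinate is conditioned to exceed a given value.

\paragraph{Concentration.} Hoeffding's inequality states that, for independent centered variables with $|\xi_k|\le b$,
\[
\PP\Big\{\Big|\sum_kc_k\xi_k\Big|>u\Big\}\le2\exp\Big(-\frac{u^2}{2b^2\sum_kc_k^2}\Big).
\]
Let $Y$ be a square integrable function of independent variables, and let $Y^{(k)}$ be obtained by resampling the $k$-th one. The Efron--Stein inequality states that $\mathrm{Var}\,Y\le\frac12\sum_k\EE(Y-Y^{(k)})^2$.

\end{document}
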